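# On coefficients of a.e. converging series of signs, of non-overlapping polynomials and of characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Paszkiewicz's condition $Vh_B<\infty$ remains necessary for a.e. convergence of $\sum a_n\Phi_n$ when only $\pm1$-valued orthonormal systems are admitted. The same holds when only non-overlapping trigonometric or Walsh polynomials are admitted, so $\log^2n$ is the exact Weyl multiplier for such polynomials. For rearrangements of the trigonometric and Walsh systems we raise the lower bound for Weyl multipliers from $\log n$ to $(\log n/\log\log n)^2$.

*2020 Mathematics Subject Classification: Primary 42C05, 42C20. Secondary 40A30, 42C10.*

## 1. Introduction

This paper asks how narrow a class of orthonormal (O.N.) systems can be and still detect every failure of the condition

$$\sum a_n\Phi_n\ \text{ converges a.e. for every O.N. system }(\Phi_n)\text{ in every }L_2\text{-space}.\tag{*}$$

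By the Rademacher–Menshov theorem, $\sum|a_n|^2\log^2n<\infty$ is sufficient for (\*). A necessary and sufficient condition was found by Paszkiewicz [12]. It was later expressed through majorizing measures and given new proofs (Paszkiewicz [13], Bednorz [1], Talagrand [14]). These results put no restriction on the system that produces divergence.

Less is known for restricted classes. Menshov showed that the multiplier $\log^2n$ cannot be lowered for uniformly bounded systems (see [8]), and Kashin [6] showed this for systems with $|\Phi_n|=1$. Tandori [15] studied the classes of coefficients belonging to uniformly bounded systems. To our knowledge it was not known whether these classes coincide with (\*).

**1.1. Notation.** We write $\|\cdot\|$ for the $L_2$-norm. For $\sum|a_n|^2=1$ let $B=\{\sum_{m\ge n}|a_m|^2;\ n\ge1\}$, and let $h_B=-\log_3(\beta-\alpha)$ on $(\alpha,\beta]$ whenever $\alpha<\beta$ are neighbouring points of $B$. Let $\mathcal F_j$ be generated by the partition of $(0,1]$ into $3^{2^j}$ equal intervals, and put

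$$V_jh=h\wedge2^j+\Big(\mathbb E\big(((h-2^j)^+)^2\mid\mathcal F_j\big)\Big)^{1/2},\qquad Vh=\lim_{i\to\infty}\|V_0\cdots V_ih\|.$$

Theorem 1.2 of [12] states that (\*) is equivalent to $Vh_B<\infty$, and that for $Vh_B=\infty$ some O.N. system makes the series diverge a.e.

By $\mathbb G$ we denote either the circle $\mathbb T=\mathbb R/\mathbb Z$ or the dyadic group $\mathbb D=\mathbb Z_2^{\mathbb N}$, with Haar probability. Their characters form the trigonometric and the Walsh system. Polynomials in the characters are *non-overlapping* if no character occurs in two of them. A *system of signs* is a $\pm1$-valued O.N. system on a probability space. □

**1.2. Theorem.** *Let $\sum|a_n|^2=1$, and let $\mathcal C$ be any one of the following classes:*

- *the systems of signs on $[0,1]$;*
- *the O.N. systems of non-overlapping trigonometric polynomials;*
- *the O.N. systems of non-overlapping Walsh polynomials.*

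*A. The series $\sum a_n\Phi_n$ converges a.e. for all $(\Phi_n)\in\mathcal C$ if and only if $Vh_B<\infty$.*

*B. If $Vh_B=\infty$, then $\sum a_n\Phi_n$ diverges a.e. for some $(\Phi_n)\in\mathcal C$.*

The proof occupies Sections 2–5. It compares each class directly with (\*), and uses [12] only to translate (\*) into $Vh_B<\infty$.

The strongest statement of this kind would have single characters in place of polynomials. We do not reach it. For decreasing $|a_n|$, condition (\*) is equivalent to $\sum|a_n|^2\log^2|a_n|<\infty$ (see [12, Theorem 1.3]), and for such sequences the next theorem misses only by an iterated logarithm. Put

$$L(x)=\frac{\log x}{\log\log x},\qquad x\ge16.$$

**1.3. Theorem.** *Let $\sum|a_n|^2<\infty$ and*

$$\sum_{0<|a_n|\le1/16}|a_n|^2L(1/|a_n|)^2=\infty.$$

*Then the trigonometric system, and also the Walsh system, has a rearrangement $(\gamma_n)$ for which $\sum a_n\gamma_n$ diverges a.e.*

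This is proved in Section 6.

A positive non-decreasing sequence $w(n)$ is a *Weyl multiplier* for a class of systems if $\sum|a_n|^2w(n)<\infty$ implies a.e. convergence for every system of the class. In 1964 Ul'yanov [16] asked for the optimal multiplier for rearrangements of the trigonometric and Walsh systems. The known bounds were

$$\log n\lesssim w(n)\lesssim\log^2n,$$

both for rearrangements and for non-overlapping polynomials (see [5]). The lower bound is due to Bochkarev [2] and Nakata for the Walsh system, and to Karagulyan [4] for the trigonometric system. Majorants of $N$ rearranged characters with $L_2$-norm of order $\log N$ were constructed in [4] and by Lewko [10], but on sets of fixed measure those examples give only $\sqrt{\log N}$. In Section 7 we deduce

**1.4. Corollary.** *For both the trigonometric and the Walsh system:*

*A. $w$ is a Weyl multiplier for all O.N. systems of non-overlapping polynomials if and only if $\liminf w(n)/\log^2n>0$.*

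*B. If $w$ is a Weyl multiplier for all rearrangements, then $\liminf w(n)/L(n)^2>0$.*

**1.5. Notation.** For a finite interval $J$ of indices the *majorant* is

$$M_J(a,\Phi)=\max_{m\in J}\Big|\sum_{n\in J,\ n\le m}a_n\Phi_n\Big|.$$

We omit $J$ when it is the whole index set. For a finite sequence $a$ we put $\|a\|_*=\sup\|M(a,\Phi)\|$, the supremum being over all O.N. systems. This is a norm. The letters $c,C$ denote positive absolute constants.

## 2. An upper estimate of majorants

In this section and in 3.1, 3.2 we fix $a_1,\dots,a_N>0$ with $\sum a_n^2=1$.

**2.1. Notation.** Put $t_n=\sum_{k<n}a_k^2$. Let $\mathcal D_j$ be the partition of $[0,1)$ into $4^j$ equal half-open intervals. The four quarters of $I\in\mathcal D_j$, from left to right, are $I_1,\dots,I_4$. Define the measures

$$\nu_j=\sum_{n:\ a_n\le8^{-j}}a_n^2\,\delta_{t_n},\qquad j\ge0.$$

They decrease with $j$ and vanish for large $j$. The intervals $[t_n,t_n+a_n^2)$ are disjoint, so

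$$\nu_j(I)\le2|I|\qquad\text{for }I\in\mathcal D_j.\tag1$$

For a probability measure $\mu$ on $[0,1)$ let

$$\Lambda(a,\mu)=\sum_{j\ge0}\sum_{I\in\mathcal D_j}\sqrt{\nu_j(I)\mu(I)},\qquad\Lambda(a)=\sup_\mu\Lambda(a,\mu).$$

The term $j=0$ shows that $\Lambda(a)\ge1$. □

This is a variant of the functionals used in [1] and [14]. The strong cut-off $a_n\le8^{-j}$ will give bounded functions in Section 3. The next lemma shows that it costs only a constant.

**2.2. Lemma.** $\|a\|_*\le7\Lambda(a)$.

*Proof.* Let $(\Phi_n)$ be O.N., and let $\tau=\tau(x)$ be the first index at which the majorant is attained. Clearly $\|a_\tau\Phi_\tau\|\le1$. For $I\in\mathcal D_j$ put

$$Y_{I,r}=\sum_{n:\ t_n\in I_r,\ a_n\le2^{-j}}a_n\Phi_n.$$

For each $n<\tau$ there is a unique interval $I$, say $I\in\mathcal D_j$, which contains $t_n$ and $t_\tau$ in different quarters. Then $a_n^2\le t_\tau-t_n<4^{-j}$. Hence

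$$\Big|\sum_{n<\tau}a_n\Phi_n\Big|\le\sum_j\sum_{I\in\mathcal D_j}1_{(t_\tau\in I)}\sum_{r=1}^3|Y_{I,r}|.$$

Take $w\ge0$ with $\|w\|=1$, and define $\mu(E)=\int_{(t_\tau\in E)}w^2$. Put $i=\lfloor j/3\rfloor$, so that $2^{-j}\le8^{-i}$. Two applications of the Schwarz inequality bound the integral of $w$ times the $j$-th term by

$$\sqrt3\sum_{I\in\mathcal D_j}\sqrt{\nu_i(I)\mu(I)}\le\sqrt3\sum_{I\in\mathcal D_i}\sqrt{\nu_i(I)\mu(I)}.$$

Each $i$ comes from three values of $j$. Taking the supremum over $w$ gives $\|M(a,\Phi)\|\le1+3\sqrt3\,\Lambda(a)$. □

## 3. Fundamental lemma for systems of signs

Fix a probability measure $\mu$ on $[0,1)$. We call $I\in\mathcal D_j$ *good* if

$$\sqrt{\nu_j(I)\mu(I)}\ge8^{-j},\qquad\nu_j(I_r)\ge\tfrac18\nu_j(I),\qquad\mu(I_r)\ge\tfrac18\mu(I)\qquad(r=1,\dots,4).$$

A selection of balanced intervals is also made in [1] and [14]. Let $\Gamma$ be the sum of $\sqrt{\nu_j(I)\mu(I)}$ over all $j$ and all good $I\in\mathcal D_j$.

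**3.1. Lemma.** *There is an absolute constant $C_0$ such that $\Gamma\ge\Lambda(a,\mu)-C_0$.*

*Proof.* The intervals violating the first condition contribute at most $\sum_j4^j8^{-j}=2$ to $\Lambda(a,\mu)$.

For $I\in\mathcal D_j$ put $\psi(I)=\mu(I)^{1/2}\nu_j(I)^{1/4}|I|^{1/4}$. By (1), $\sqrt{\nu_j(I)\mu(I)}\le2\psi(I)$. If $\psi(I)=0$, then $\psi$ vanishes on the quarters of $I$. Otherwise let $p_r=\mu(I_r)/\mu(I)$ and $q_r=\nu_j(I_r)/\nu_j(I)$. Since $\nu_{j+1}\le\nu_j$,

$$\sum_r\psi(I_r)\le\psi(I)\sum_rp_r^{1/2}q_r^{1/4}(1/4)^{1/4}.$$

By the inequality of means the last sum is at most $1$, with equality only if all $p_r$ and $q_r$ equal $1/4$. By compactness there is an absolute $\delta>0$ such that the sum is at most $1-\delta$ whenever some $p_r$ or $q_r$ is at most $1/8$.

The differences $\psi(I)-\sum_r\psi(I_r)$ are therefore non-negative, and they add up to $\psi([0,1))=1$. So the intervals violating the second or third condition contribute at most $2/\delta$. □

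The next construction descends from [12, Lemma 2.1].

**3.2. Lemma.** *There are real functions $f_1,\dots,f_N\in L_2(\mu)$ such that*

$$|f_n|\le1,\qquad\Big\|\sum c_nf_n\Big\|^2\le\sum c_n^2\quad\text{for all }c\in\mathbb R^N,\tag2$$

$$\int\sum_{n:\ t_n\le t}a_nf_n(t)\,d\mu(t)=\frac{\Gamma}{64}.\tag3$$

*Proof.* For a good $I\in\mathcal D_j$ define $g_I\in\mathbb R^N$, $e_I\in L_2(\mu)$ and a number $\kappa_I$ by

$$g_I(n)=a_n1_{(a_n\le8^{-j})}\Big(\frac{1_{I_1}(t_n)}{\nu_j(I_1)}-\frac{1_{I_3}(t_n)}{\nu_j(I_3)}\Big),\qquad e_I=\frac{1_{I_2}}{\mu(I_2)}-\frac{1_{I_4}}{\mu(I_4)},$$

$$\kappa_I=\frac{\sqrt{\nu_j(I)\mu(I)}}{64}.$$

Put $f_n=\sum_{I\text{ good}}\kappa_Ig_I(n)e_I$.

We have $\sum_na_ng_I(n)=0$. If $I'\subsetneq I$ are good, then $g_I$ is a constant multiple of $(a_n)$ on the support of $g_{I'}$. Thus the vectors $g_I$ are mutually orthogonal. Similarly, so are the functions $e_I$. Moreover $\|g_I\|^2\le16/\nu_j(I)$ and $\|e_I\|^2\le16/\mu(I)$. The operator

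$$c\mapsto\sum c_nf_n=\sum_I\kappa_I\langle c,g_I\rangle e_I$$

therefore has norm at most $\max_I\kappa_I\|g_I\|\,\|e_I\|\le1$.

If $g_I(n)e_I(t)\ne0$, then $t_n$ and $t$ lie in different quarters of $I$. For given $n$ and $t$ this happens for at most one $I$, and then

$$|f_n(t)|\le\kappa_I\cdot\frac{8a_n}{\nu_j(I)}\cdot\frac8{\mu(I)}=\frac{a_n}{\sqrt{\nu_j(I)\mu(I)}}\le1.$$

This proves (2). Finally, $\sum_{t_n\le t}a_ng_I(n)$ equals $1$ for $t\in I_2$ and $0$ for $t\in I_4$. So the integral in (3) equals $\sum_I\kappa_I$. □

We now turn these functions into signs by Krivine's device [9]. For a related use of Grothendieck's inequality see Kashin [7].

**3.3. Lemma.** *Let $f_1,\dots,f_N$ satisfy (2), and let $t$ be a random point with law $\mu$. On an extended probability space there is a system of signs $(\Phi_n)$ with $\mathbb E(\Phi_n\mid t)=f_n(t)/4$.*

*Proof.* The Gram matrix $G=(\langle f_n,f_k\rangle)$ has operator norm at most $1$. So do its entrywise powers, since they are submatrices of its tensor powers. Hence the matrix $H_{nk}=\sin(\pi G_{nk}/8)$ has norm at most $\sinh(\pi/8)<1$. Its diagonal is non-negative, so $R=\mathrm{Id}-H+\operatorname{diag}H$ is a covariance matrix with unit diagonal.

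Let $\zeta_n$ be the signs of the coordinates of a centred Gaussian vector with covariance $R$, independent of $t$. For $n\ne k$,

$$\mathbb E\zeta_n\zeta_k=\tfrac2\pi\arcsin R_{nk}=-G_{nk}/4.$$

Let $\xi_n$ be signs which, given $t$, are independent with means $f_n(t)/2$. Then $\mathbb E\xi_n\xi_k=G_{nk}/4$ for $n\ne k$. It remains to take $\Phi=\xi$ or $\Phi=\zeta$ according to one independent fair coin. □

**3.4. Fundamental Lemma.** *For every non-zero finite sequence $a$ of complex numbers there is a system of signs $\Phi$ such that*

$$P\big(M(a,\Phi)>c\|a\|_*\big)\ge c.$$

*Proof.* Since $\mathbb EM(a,\Phi)^2\le\|a\|_*^2$, by the Paley–Zygmund inequality it suffices to find $\Phi$ with $\mathbb EM(a,\Phi)\ge c\|a\|_*$.

One of $\operatorname{Re}a$, $\operatorname{Im}a$ has norm at least $\|a\|_*/2$, and for real $\Phi$ its majorant does not exceed that of $a$. Signs of coefficients can be absorbed in $\Phi_n$, and zero coefficients can be given independent symmetric signs. So we may assume $a_n>0$ and $\sum a_n^2=1$.

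If $\Lambda(a)\le4C_0$, take independent symmetric signs and use Khintchine's inequality. Otherwise choose $\mu$ with $\Lambda(a,\mu)\ge\Lambda(a)/2$. Lemmas 3.1–3.3 give

$$\mathbb EM(a,\Phi)\ge\mathbb E\sum_{n:\ t_n\le t}a_n\Phi_n=\frac\Gamma{256}\ge\frac{\Lambda(a)}{1024}.$$

In both cases $\mathbb EM(a,\Phi)\ge c\Lambda(a)$, and Lemma 2.2 applies. □

## 4. Separation of spectra

We show that every finite system of signs can be imitated, up to a common sign, by functions with almost disjoint spectra. The idea is to make the functions approximate eigenvectors, with different eigenvalues, of one convolution operator.

The sum of transpositions in (4) below is a Jucys–Murphy element. The idea of realizing an operator by exchanges with many copies of a state comes from quantum information theory; compare [11].

**4.1. Lemma.** *Let $\phi_1,\dots,\phi_N$ be a system of signs and $\epsilon>0$. There are an integer $d$, disjoint sets $\Sigma_1,\dots,\Sigma_N$ of characters of $\mathbb Z_2^d$, and random functions $F_k:\mathbb Z_2^d\to\{-1,1\}$ such that:*

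*1° for each $x$, the vector $(F_k(x))_k$ is the product of a sign and a random vector distributed as $(\phi_k)_k$;*

*2° $\mathbb E\|F_k-P_kF_k\|^2\le\epsilon$, where $P_k$ is the orthogonal projection onto the span of $\Sigma_k$.*

*Proof.* Fix distinct positive numbers $p_1,\dots,p_N$ with sum $1$, and a large integer $n$. Let $v=(v_0,\dots,v_n)$ be independent random points of the space carrying the $\phi_k$. Let $l_1,\dots,l_n$ be independent indices with $P(l_i=l)=p_l$, independent of $v$. Put

$$H_k(v)=\phi_k(v_0)\prod_{i=1}^n\phi_{l_i}(v_i).$$

Permutations of $\{0,\dots,n\}$ act on $v$ from the left, by permuting its coordinates. They do not act on the $l_i$. Let $T$ be the set of all transpositions and $T_0$ the set of those fixing $0$. Then

$$\frac1n\Big(\sum_{\tau\in T}H_k(\tau v)-\sum_{\tau\in T_0}H_k(\tau v)\Big)=\frac1n\sum_{i=1}^nH_k((0\,i)v)=H_k(v)\cdot\frac1n\sum_{i=1}^nZ_i,\tag4$$

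where $Z_i=\phi_k(v_0)\phi_{l_i}(v_0)\phi_k(v_i)\phi_{l_i}(v_i)$. Given $v_0$, the $Z_i$ are independent signs with mean

$$\sum_lp_l\,\phi_k(v_0)\phi_l(v_0)\langle\phi_k,\phi_l\rangle=p_k.$$

So (4) differs from $p_kH_k(v)$ by at most $1/n$ in mean square.

Put $s=n^3$ and $d=2s$. Choose $\tau_1,\dots,\tau_s$ uniformly in $T_0$ and $\tau_{s+1},\dots,\tau_{2s}$ uniformly in $T$, independently of each other and of everything else. For $x\in\mathbb Z_2^d$ define

$$g(x)=\tau_1^{x_1}\cdots\tau_d^{x_d},\qquad F_k(x)=H_k(g(x)v).$$

Fix $x$. The point $v'=g(x)v$ has the law of $v$ and is independent of all $\tau_i$ and $l_i$. This gives 1°.

Let $e_i$ be the $i$-th unit vector and $g_i$ the product of the first $i-1$ factors of $g(x)$. Then

$$g(x+e_i)=\tau_i'\,g(x),\qquad\tau_i'=g_i\tau_ig_i^{-1}.$$

The permutation $g_i$ depends only on $\tau_1,\dots,\tau_{i-1}$, and it fixes $0$ if $i\le s$. Hence $(\tau'_i)$ has the same joint law as $(\tau_i)$.

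Consider the non-random convolution operator

$$KF(x)=\frac1{ns}\Big(\sharp T\sum_{i>s}F(x+e_i)-\sharp T_0\sum_{i\le s}F(x+e_i)\Big).$$

We have $F_k(x+e_i)=H_k(\tau'_iv')$. Given $v'$ and $(l_i)$, the value $KF_k(x)$ is thus a sum of independent terms, and its mean is the left side of (4) at $v'$. Since $\sharp T+\sharp T_0=n^2$, its variance is at most $n^4/(n^2s)=1/n$. Therefore

$$\mathbb E\|KF_k-p_kF_k\|^2\le2/n.$$

The characters are eigenvectors of $K$. Let $\delta=\frac13\min_{k\ne l}|p_k-p_l|$, and let $\Sigma_k$ consist of the characters whose eigenvalue lies within $\delta$ of $p_k$. These sets are disjoint. Parseval's identity gives $\mathbb E\|F_k-P_kF_k\|^2\le2/(n\delta^2)$, which is at most $\epsilon$ for large $n$. □

**4.2. Corollary.** *Let $\phi$ be a finite system of signs with $P(M(a,\phi)>t)\ge\rho$, where $t,\rho>0$. Then on some $\mathbb G^d$ there is an O.N. system $\Phi$ of non-overlapping polynomials with $P(M(a,\Phi)>t/2)\ge\rho/4$.*

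*Proof.* By 1°, the measure of $\{x:M(a,F)(x)>t\}$ has expectation at least $\rho$. So it is at least $\rho/2$ with probability at least $\rho/2$. By 2° and Markov's inequality, for small $\epsilon$ one of these realizations also has all $\|F_k-P_kF_k\|$ as small as we wish. The majorant depends continuously on the system in $L_2$, so for $\mathbb G=\mathbb D$ we can take $\Phi_k=P_kF_k/\|P_kF_k\|$.

For $\mathbb G=\mathbb T$, compose with the measure-preserving map $\mathbb T^d\to\mathbb Z_2^d$ which records in which half of the circle each coordinate lies. The character $\prod_{i\in A}(-1)^{x_i}$ becomes a function whose frequencies $\xi\in\mathbb Z^d$ all satisfy $\{i:\xi_i\ne0\}=A$. So the spectra stay disjoint. Truncate the Fourier series far enough and normalize. □

## 5. The construction of divergent series

**5.1. Lemma.** *Let $\epsilon>0$ and let $J_1<J_2<\dots$ be finite intervals of indices. Suppose that for each $s$ there is an O.N. system $(\Phi_n)_{n\in J_s}$ of non-overlapping polynomials on some $\mathbb G^{d_s}$ with*

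$$P\big(M_{J_s}(a,\Phi)>\epsilon\big)\ge\epsilon.$$

*Then $\sum a_n\Psi_n$ diverges a.e. for some O.N. system $(\Psi_n)$ of non-overlapping polynomials on $\mathbb G$. If all $\Phi_n$ are characters, $(\Psi_n)$ can be taken to be a rearrangement of all characters of $\mathbb G$.*

*Proof.* Dropping every second interval, we may assume that the gaps between the $J_s$ are non-empty. Multiplying each block by a non-trivial character of a new variable, we may assume that no $\Phi_n$ has a constant term.

We define $\Psi_n$ by induction on $s$. The gap before $J_s$ is filled with the first characters not used so far, in a fixed enumeration. For $n\in J_s$ we put $\Psi_n=\Phi_n\circ\pi_s$, with $\pi_s:\mathbb G\to\mathbb G^{d_s}$ chosen below. Let $E_s=\{M_{J_s}(a,\Psi)>\epsilon\}$. We require that distinct characters occurring in the block become distinct unused characters, and that

$$P(A\cap E_s)\ge\tfrac\epsilon2P(A)\quad\text{for all }A\text{ in the algebra generated by }E_1,\dots,E_{s-1}.\tag5$$

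For $\mathbb G=\mathbb D$ the block depends on finitely many binary coordinates. We move them to coordinates not used before, which makes $E_s$ independent of the earlier events.

For $\mathbb G=\mathbb T$ take $\pi_s(x)=(Qx,Q^2x,\dots,Q^{d_s}x)$ with a large integer $Q$. For each non-zero $\xi\in\mathbb Z^{d_s}$ we have $|\sum\xi_iQ^i|\to\infty$ as $Q\to\infty$. This gives the first requirement. By the Riemann–Lebesgue lemma it also shows that the law of $\pi_s$, conditioned on any fixed set of positive measure, tends weakly to Haar measure. The set $\{M_{J_s}(a,\Phi)>\epsilon\}$ is open, so (5) holds for large $Q$.

By (5), almost every point lies in infinitely many $E_s$, and there the Cauchy condition fails. Since the gaps are non-empty, every character is eventually used. □

**5.2. Proof of Theorem 1.2.** If $Vh_B<\infty$, then (\*) holds by [12], and the series converges a.e. for every system. It remains to prove B.

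Let $Vh_B=\infty$. By [12], the partial sums $S_m$ for some O.N. system diverge on a set of positive measure. Hence $\|\sup_{m>n}|S_m-S_n|\,\|$ is bounded below, uniformly in $n$. By monotone convergence there are finite intervals $J_1<J_2<\dots$ with

$$\inf_s\|(a_n)_{n\in J_s}\|_*>0.\tag6$$

By Lemma 3.4 there are $\epsilon>0$ and systems of signs $(\phi_n)_{n\in J_s}$ with $P(M_{J_s}(a,\phi)>\epsilon)\ge\epsilon$ for all $s$.

Take these systems independent, and multiply each by its own independent symmetric sign. Give independent symmetric signs to all remaining indices. This is a system of signs, and it can be realized on $[0,1]$. By the Borel–Cantelli lemma the series diverges a.e.

For the two classes of polynomials, apply Corollary 4.2 to each block and then Lemma 5.1. □

## 6. Rearranged systems of characters

The polynomials of Section 4 have too many terms to be useful here, so we need an economical construction. It is a tensor product of decompositions of a finite plane into lines. Orderings by direction also underlie the examples in [4], which builds on Demeter [3], and in [10]. The product below differs in having modulus one on most of the group.

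**6.1. Lemma.** *Let $m\ge2$ and let $q_1,\dots,q_m\ge2m$ be prime powers. Put $Q=q_1\cdots q_m$ and $G=\prod_j\mathbb F_{q_j}^2$. There are distinct characters $\gamma_1,\dots,\gamma_N$ of the additive group $G$ and numbers $b_n$ with $|b_n|=1/Q$ such that*

$$\mathbb EM(b,\gamma)\ge m/32.$$

*Proof.* First consider one plane $\mathbb F_q^2$, $q\ge4$. Let $\ell_0,\dots,\ell_q$ be its lines through the origin. Put $\beta=\pi/(q+1)$, $\omega=e^{2i\beta}$ and

$$f_k=\omega^k\Big(1_{\ell_k}-\frac1q\Big),\qquad f=\sum_{k=0}^qf_k.$$

The function $1_{\ell_k}-1/q$ is $1/q$ times the sum of the non-trivial characters which equal $1$ on $\ell_k$. Any two of the lines span the plane, so the $f_k$ are non-overlapping.

Since $\sum_k\omega^k=0$, for $x\in\ell_k\setminus\{0\}$ we have

$$f(x)=\omega^k,\qquad f_k(x)=\Big(1-\frac1q\Big)f(x),\qquad\sum_{l<k}f_l(x)=z_kf(x),\tag7$$

where $z_k=-\frac1q\sum_{r=1}^k\omega^{-r}$. Summing the sines gives

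$$\operatorname{Im}z_k=\frac{\cos\beta-\cos(2k+1)\beta}{2q\sin\beta}.$$

The average of this over $k=0,\dots,q$ is

$$\frac{\cot\beta}{2q}\ge\frac18,\tag8$$

because $\tan\beta\le4\beta/\pi$.

Now let a superscript $j$ refer to the $j$-th plane. The products

$$F_l(x)=\prod_jf^j_{l_j}(x_j),\qquad l=(l_1,\dots,l_m),$$

are non-overlapping, and all their non-zero coefficients have modulus $1/Q$. Order the $F_l$ lexicographically and list the terms of each one consecutively. This defines $\gamma_n$ and $b_n$.

Suppose that all $x_j\ne0$, and define $k=(k_j)$ by $x_j\in\ell^j_{k_j}$. Group the indices $l$ preceding $k$ by the first place at which they differ from $k$. By (7),

$$\sum_{l<k}F_l(x)=\sum_{j=1}^m\ \prod_{i<j}f^i_{k_i}(x_i)\cdot\sum_{r<k_j}f^j_r(x_j)\cdot\prod_{i>j}f^i(x_i)=\prod_{i=1}^mf^i(x_i)\cdot\sum_{j=1}^m\rho_jz^j_{k_j},$$

where $\rho_j=\prod_{i<j}(1-1/q_i)\ge1/2$. The product in front has modulus $1$, so

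$$M(b,\gamma)(x)\ge\sum_j\rho_j\operatorname{Im}z^j_{k_j}.$$

The event that all $x_j\ne0$ has probability at least $1/2$. On it each $k_j$ is uniformly distributed, so by (8) the conditional mean of the right side is at least $m/16$. □

**6.2. Lemma.** *For each $m\ge64$ there are $N\le m^{Cm}$ distinct characters $\gamma_n$ of $\mathbb G^2$, numbers $|b_n|\le3/\sqrt N$, and a level $y\in[1,3\sqrt N]$ such that*

$$y^2P\big(M(b,\gamma)\ge y\big)\ge10^{-4}m^2.$$

*Proof.* We first obtain $\mathbb EM(b,\gamma)\ge m/32$ on $\mathbb G^2$. Note that $N\le Q^2$ in Lemma 6.1.

For $\mathbb G=\mathbb D$, let all $q_j$ equal the power of two in $[2m,4m)$. Then $G$ is a quotient of $\mathbb D^2$, and Lemma 6.1 applies directly.

For $\mathbb G=\mathbb T$, let $q_j$ be the first $m$ primes exceeding $2m$. They are at most $Cm^2$ by Chebyshev's estimate, and $G\cong\mathbb Z_Q^2$. Write the characters of $G$ as $e^{2\pi i\xi\cdot u/Q}$ with $|\xi_1|,|\xi_2|\le Q/2$. The average of $e^{2\pi i\xi\cdot x}$ over the square of side $1/Q$ centred at $u/Q$ is $s_\xi e^{2\pi i\xi\cdot u/Q}$, where

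$$s_\xi=\prod_{r=1,2}\frac{\sin(\pi\xi_r/Q)}{\pi\xi_r/Q}\ge\frac4{\pi^2}>\frac13.$$

Use the same frequencies on $\mathbb T^2$, with the coefficients divided by $s_\xi$. The partial sums on $G$ are then averages of those on $\mathbb T^2$, so the mean of the majorant does not decrease.

In both cases $M=M(b,\gamma)\le3\sqrt N$. If the asserted inequality failed for every $y\ge m/64$, we would have

$$\mathbb EM\le\frac m{64}+\int_{m/64}^\infty\frac{10^{-4}m^2}{y^2}\,dy<\frac m{32},$$

a contradiction. □

The next lemma passes to prescribed coefficients.

**6.3. Lemma.** *Let $\gamma_n$ be finitely many distinct characters of $\mathbb G^d$ and let $t>0$. Suppose that*

$$|b_n|\le|a_n|/2,\qquad\sum|a_n|^2\le t^2/32,\qquad P\big(M(b,\gamma)\ge t\big)\ge1/4.$$

*Then there are distinct characters $\gamma'_n$ of $\mathbb G^{d+1}$ with $P(M(a,\gamma')\ge t/8)\ge1/50$.*

*Proof.* The number $b_n$ lies in the convex hull of $\pm a_n,\pm ia_n$. Choose independent random $\kappa_n\in\{0,1,2,3\}$ such that $a'_n=i^{\kappa_n}a_n$ has mean $b_n$. For each $x$, Kolmogorov's inequality shows that $M(a'-b,\gamma)(x)>t/2$ with probability at most $1/8$. So for some choice of the $\kappa_n$ we have $M(a',\gamma)\ge t/2$ on a set of measure at least $1/8$.

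Take distinct characters $\chi_0,\dots,\chi_3$ of $\mathbb G$ and put $\gamma'_n(x,u)=\gamma_n(x)\chi_{\kappa_n}(u)$. Fix $x$ in the above set and an index $m$ at which $M(a',\gamma)(x)$ is attained. Let $z_r$ be the sum of $a_n\gamma_n(x)$ over $n\le m$ with $\kappa_n=r$. Then $|\sum_ri^rz_r|\ge t/2$, so the vector $z=(z_r)$ has Euclidean norm $|z|\ge t/4$.

The $m$-th partial sum of $\sum a_n\gamma'_n(x,\cdot)$ is $h=\sum_rz_r\chi_r$. It satisfies $\|h\|=|z|$ and $|h|\le2|z|$. Hence $|h|\ge|z|/2$ on a set of measure at least $3/16$. Finally $\frac18\cdot\frac3{16}>\frac1{50}$. □

**6.4. Proof of Theorem 1.3.** Let $\alpha$ run over the sufficiently small powers of $1/2$, and put $A_\alpha=\{n:2\alpha\le|a_n|<4\alpha\}$. These sets are finite, and by hypothesis

$$\sum_\alpha\sharp A_\alpha\,\alpha^2L(1/\alpha)^2=\infty.\tag9$$

For each $\alpha$ apply Lemma 6.2 with the largest $m$ satisfying $m^{Cm}\le\alpha^{-1/2}$. Then $m\ge cL(1/\alpha)$ and $\alpha y\sqrt N\le3\alpha N\le1$. Let $K$ be the power of two with

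$$1\le K\alpha y\sqrt N<2.$$

Let $D$ be the sum of the characters of $\mathbb G$ with numbers $0,\dots,K-1$ (in Paley's order for $\mathbb D$). Then $|D|\ge K/2$ on a set of measure at least $1/K$. With a non-trivial character $\chi$ of $\mathbb G$, consider the polynomial on $\mathbb G^4$

$$\frac{\alpha\sqrt N}3\,\chi(v)D(u)\sum_{n\le N}b_n\gamma_n(x).\tag{10}$$

Expand it, listing consecutively the $K$ terms that belong to each $n$. It has $NK\le2\alpha^{-5/4}$ terms, with coefficients of modulus at most $\alpha$. Its majorant is at least $1/6$ with probability

$$p_\alpha\ge\frac{10^{-4}m^2}{y^2K}\ge c\,NK\,\alpha^2L(1/\alpha)^2.\tag{11}$$

Cut $A_\alpha$ into *packets* of $NK$ indices, leaving fewer than $NK$ indices over. To the indices of each packet, in increasing order, assign the terms of a copy of (10) in its own variables. To every index outside the packets assign the coefficient $0$ and a non-trivial character of its own variable. We obtain coefficients $\tilde b_n$ with $|\tilde b_n|\le|a_n|/2$, and distinct characters $\tilde\gamma_n$. By (9), (11) and the convergence of $\sum_\alpha\alpha^{3/4}L(1/\alpha)^2$, the probabilities $p_\alpha$, summed over all packets, add up to infinity.

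Given $n_0$, we can therefore choose $J=(n_0,n_1]$ so that the packets contained in $J$ have probabilities adding up to at least $1$. By independence, with probability at least $1-1/e>1/2$ one of these packets has majorant at least $1/6$.

The vector of partial sums over $J$ is a sum of independent random vectors $X_r\in\ell_\infty(J)$, one for each packet meeting $J$. They are symmetric because of the factor $\chi$. Lévy's inequality

$$P\big(\max_r\|X_r\|_\infty\ge t\big)\le2P\Big(\Big\|\sum_rX_r\Big\|_\infty\ge t\Big)$$

gives $P(M_J(\tilde b,\tilde\gamma)\ge1/6)\ge1/4$.

For large $n_0$, Lemma 6.3 applies on $J$ with $t=1/6$. It yields distinct characters $\gamma'_n$ with $P(M_J(a,\gamma')\ge1/48)\ge1/50$. Since $n_0$ can be arbitrarily large, Lemma 5.1 completes the proof. □

## 7. Applications to Weyl multipliers

**7.1. Proof of Corollary 1.4.** Sufficiency in A is the Rademacher–Menshov theorem.

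For the other assertions let $g(n)=\log n$ in case A and $g(n)=L(n)$ in case B, and suppose that $\liminf w(n)/g(n)^2=0$. Choose large $n_s$ with $n_{s+1}>2n_s$ and $w(n_s)\le2^{-s}g(n_s)^2$. Put

$$a_n=\frac1{\sqrt{n_s}\,g(n_s)}\quad\text{for }n\in J_s=(n_s/2,n_s],$$

and $a_n=0$ for all other $n$. Then $\sum a_n^2w(n)<\infty$, and in particular $\sum a_n^2<\infty$.

In case A we use Menshov's estimate $\|(1,\dots,1)\|_*\ge c\sqrt N\log N$ for $N$ terms (see [8]). It gives (6), which is all that the construction in 5.2 requires.

In case B we have $L(1/a_n)\ge L(n_s)/2$ on $J_s$. So each $J_s$ contributes at least $1/8$ to the series in Theorem 1.3, and that theorem applies. □

**7.2. Remark.** The iterated logarithm enters only through the condition $q_j\ge2m$ in Lemma 6.1, which keeps the factors $\rho_j$ away from zero. We do not know whether it can be removed. The optimal multiplier in Ul'yanov's problem is thus located between $(\log n/\log\log n)^2$ and $\log^2n$, but not determined. It also remains open whether the system in Theorem 1.2 B can be a rearrangement of the trigonometric or Walsh system.
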